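\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lam}{\lambda}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Failure of BV bounds for isentropic gas flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one-dimensional isentropic gas dynamics, with pressure $p=\rho^\gamma$ and any $\gamma>1$, admits no a priori bound on the total variation. Arbitrarily small BV perturbations of a fixed Riemann datum with positive densities generate exact entropy solutions whose variation becomes arbitrarily large in an arbitrarily short time. In particular, every locally Lipschitz TVD field on the state space is constant.

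We then prove that there are BV data, with density bounded away from zero, for which no BV entropy solution exists on any time interval. There are also smooth BV data, with density bounded away from zero, for which no global entropy solution has uniformly bounded variation. If the initial density may vanish at one point, we obtain an exact solution whose variation blows up at a positive, finite time. All of the examples rely on states close to vacuum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The isentropic flow of a polytropic gas is governed, in the mass coordinate $X$, by the $p$-system
\begin{equation}\label{psys}
\tau_t-u_X=0,\qquad u_t+p_X=0,\qquad p=\tau^{-\gamma},\qquad \gamma>1 .
\end{equation}
Here $u$ is the velocity and $\rho=1/\tau$ is the density. We ask whether solutions with BV data, and with initial density bounded away from zero, satisfy
\begin{equation}\label{question}
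\var\rho(t,\cdot)+\var u(t,\cdot)\le C_0\qquad\text{for all }t\ge0,
\end{equation}
with $C_0$ depending only on the data. (We use $\rho$ rather than $\tau$, since $\tau$ can become large merely because the gas expands.)

Such bounds are known for data of small variation \cite{gl} or small oscillation \cite{gl_lax}, and when the product of $\gamma-1$ and the initial variation is small \cite{ns}. They also hold for small perturbations of stable Riemann solutions without vacuum \cite{bc}. For $\gamma=1$, and for pressure laws satisfying Bakhvalov's condition, no smallness is needed \cite{nish,bakh}. For every $\gamma>1$ bounded entropy solutions exist globally \cite{dip83,lpt,lps}, but their construction gives no control of the variation.

The negative results have mostly concerned methods of proof. Chen and Jenssen \cite{cj0} showed that \eqref{psys} has no non-degenerate $C^2$ field whose variation is non-increasing across all Glimm interactions. In \cite{cj} they ruled out non-degenerate TVD (total variation diminishing) fields for exact solutions on invariant regions, under an assumption on the asymptotic outcome of shock-rarefaction interactions. Bressan, Chen and Zhang \cite{bcz14,bcz18}, and with Zhu \cite{bczz}, constructed \emph{approximate} solutions with unbounded variation, in which the wave strengths are exact but the wave speeds are not. In \cite{bcz14} they conjectured that BV bounds nevertheless hold for exact solutions.

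Two instabilities of exact solutions are known. Jenssen \cite{jen} found immediate blowup of $\var\rho$ for $\gamma>3$ and data that approach vacuum. Krupa \cite{kr24} obtained BV blowup by convex integration for a specially designed pressure law, with solutions that are not required to satisfy an entropy inequality.

We answer the question in the negative for every $\gamma>1$. Informally, the results are as follows.
\begin{itemize}
\item[I.] Growth of variation: arbitrarily small BV perturbations of a fixed Riemann datum produce exact solutions of arbitrarily large variation; see Theorem \ref{growth}.
\item[II.] No TVD fields: a non-constant, locally Lipschitz field is never TVD, and its variation cannot be bounded by any function of its initial variation; see Theorem \ref{notvd}.
\item[III.] Blowup: if the density vanishes at one point, the variation of an exact solution can become infinite at a positive time; see Theorem \ref{blowup}.
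\item[IV.] Non-existence: there are BV data, with density bounded away from zero, for which \eqref{question} fails for \emph{every} entropy solution and \emph{every} $C_0$; see Theorem \ref{nonexist}.
\end{itemize}

The mechanism is a train of $N$ backward shocks, of total strength one, which runs into very thin gas. When the two leading shocks merge, the density behind the train drops by a fixed factor, however weak these two shocks are. A very small forward compression, arriving from the front, then restores that density. Repeating this $N-1$ times gives $N-1$ oscillations of fixed size at bounded cost.

The amplification of waves by a shock near vacuum, and the use of two rarefactions to carry waves from positive density to low density, both appear in \cite{bcz14}. It is also shown there that the resulting single-shock example fails for exact solutions, because the amplified waves break and cancel. We avoid this by constructing the solution backward from its last characteristic. The proof of IV uses the relative entropy method \cite{dip79}, with the weights and shifts of \cite{lv,kv} and the control of the shift from \cite{kr19}.

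\section{Solutions and TVD fields}
\subsection{Riemann invariants and symmetries}\label{sym}
Set
\[
\alpha=\frac{\gamma-1}{2},\qquad \kappa=\frac{\sqrt\gamma}{\alpha},\qquad
h=\kappa\rho^\alpha,\qquad \lam=\sqrt\gamma\,\rho^{\alpha+1},\qquad r=u-h,\qquad s=u+h .
\]
For Lipschitz solutions, \eqref{psys} is equivalent to $r_t-\lam r_X=0$, $s_t+\lam s_X=0$. The state space is $\cH=\{s>r\}$.

The system is invariant under dilations of $(t,X)$, under addition of a constant to $u$, and under the reflection $(X,u)\mapsto(-X,-u)$. It is also invariant under the \emph{$\delta$-scaling}
\[
(\rho,u)(t,X)\mapsto(\delta^{1/\alpha}\rho,\,\delta u)(t,\delta^{-1-1/\alpha}X),
\]
which multiplies $r$, $s$ and physical lengths by $\delta$.

A pair of states $U_\pm$ with $\rho_\pm>0$ is \emph{critical} if $s_-=r_+$. This is the threshold for the appearance of vacuum in the Riemann problem. We write $U^R$ for the Riemann datum, equal to $U_-$ on the negative axis and to $U_+$ on the positive axis. Perturbations are measured, in the components $(\rho,u)$, by $\|w\|=\sup|w|+\var w$.

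\subsection{Classes of solutions}
A weak solution $V$ of \eqref{psys} on $[0,T]\times\RR$ is \emph{piecewise Lipschitz} if it takes values in a compact subset of $\cH$ and, away from finitely many points, is locally Lipschitz on each side of finitely many Lax shocks. Such a solution satisfies the entropy inequality for every convex entropy \cite[Chapter 8]{daf}.

\begin{definition}
A function $\vp$ on an open set $\Omega\subset\cH$ is an {\em exact TVD field} if $t\mapsto\var\vp(V(t))$ is non-increasing on $[0,T]$ for every piecewise Lipschitz solution $V$ with values in $\Omega$.
\end{definition}

To allow for vacuum we also use the Eulerian equations for $U=(\rho,\mu)$, where $\mu=\rho u$:
\begin{equation}\label{euler}
\rho_t+\mu_x=0,\qquad \mu_t+(\mu u+p)_x=0,\qquad E_t+\big((E+p)u\big)_x\le0 .
\end{equation}
Here $E=\frac12\rho u^2+\Pi(\rho)$ and $\Pi(\rho)=\rho^\gamma/(\gamma-1)$. Let $K_M=\{0\le\rho\le M,\ |\mu|\le M\rho\}$.

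\begin{definition}
An {\em entropy solution} is a distributional solution of \eqref{euler} with values in some $K_M$. It is a {\em BV solution with bound $M$} on a time interval if it takes values in $K_M$ and $\var\rho(t)+\var\mu(t)\le M$ on that interval.
\end{definition}

The fluxes are Lipschitz on $K_M$, so BV solutions are Lipschitz in time with values in $L^1_{loc}$. The mass coordinate of $U$ is the Lipschitz function $m$ with $m_x=\rho$, $m_t=-\mu$ and $m(0,0)=0$. Each piecewise Lipschitz solution $V$ has a unique \emph{Eulerian form}, an entropy solution with $U(t,x)=V(t,m(t,x))$ \cite{wag}. The two forms have the same variations.

\section{Trains of shocks}
\subsection{Backward shocks}
A backward shock with left density $\rho_l$ and right density $\rho_r>\rho_l$ has velocity jump and speed given by
\[
u_l-u_r=w:=\sqrt{(p_r-p_l)(\tau_l-\tau_r)},\qquad
\frac{dX}{dt}=-\sigma,\qquad \sigma:=\sqrt{\frac{p_r-p_l}{\tau_l-\tau_r}}\in(\lam_l,\lam_r).
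\]
Its \emph{strength} is
\[
d:=r_l-r_r=w+h_r-h_l .
\]
In particular $0<h_r-h_l<d$ and $|s_r-s_l|<d$.

As a function of $(\rho_l,\rho_r)$, the strength satisfies $\partial d/\partial\rho_l<0<\partial d/\partial\rho_r$. It vanishes on the diagonal, and it tends to $\infty$ as $\rho_l\to0$ or $\rho_r\to\infty$. Hence we may write $\rho_r=F_d(\rho_l)$, where $F_d$ is a smooth bijection of $(0,\infty)$ with $F_d'>0$, and $F_d(\rho)$ increases with $d$.

\begin{lemma}\label{shocks}
Let $d,d'>0$ and $c_0=\min\{\frac1{2\kappa},\frac13\}$. Then:
\begin{itemize}
\item[(i)] $F_{d+d'}<F_{d'}\circ F_d$;
\item[(ii)] if $\rho^\alpha\le c_0d$, then $\frac14\rho^\gamma d^{-2}\le F_d^{-1}(\rho)\le4\rho^\gamma d^{-2}$.
\end{itemize}
\end{lemma}
\begin{proof}
For $\rho_0<\rho_1<\rho_2$ the Cauchy--Schwarz inequality gives $w(\rho_0,\rho_2)>w(\rho_0,\rho_1)+w(\rho_1,\rho_2)$. The inequality is strict because the two shocks have different speeds. The same inequality then holds for the strengths, and (i) follows.

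For (ii), put $\rho_l=F_d^{-1}(\rho)$ and $z=\rho_l/\rho$. Then
\[
\rho_l=\rho^\gamma w^{-2}(1-z^\gamma)(1-z).
\]
Since $h(\rho)\le d/2$ we have $d/2\le w\le d$, which gives the upper bound. Consequently $z\le4\rho^{2\alpha}d^{-2}\le\frac12$, which gives the lower bound.
\end{proof}

\subsection{Merging the leading shocks}
An \emph{$n$-train} consists of $n$ backward shocks separating states with
\[
r=0,\ -2^{1-n},\ -2^{2-n},\ \dots,\ -\tfrac12,\ -1,
\]
listed from left to right. Its total strength is $1$. The density behind it is obtained from the density ahead of it by the map
\[
\Theta_1=F_1,\qquad
\Theta_n=F_{1/2}\circ F_{1/4}\circ\dots\circ F_{2^{1-n}}\circ F_{2^{1-n}}\quad(n\ge2).
\]
When its two leading shocks merge, an $n$-train becomes an $(n-1)$-train. The next lemma shows that the effect behind the train does not fade as $n\to\infty$.

\begin{lemma}\label{osc}
There is $\rho^*>0$, with $h(\rho^*)<1$, such that the densities $a_n:=\Theta_n^{-1}(\rho^*)$ satisfy
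\[
\Theta_{n-1}(a_n)\le\rho^*/e\qquad\text{for all }n\ge2 .
\]
Moreover $\rho^*>a_1>a_2>\cdots$ and $\log(1/a_n)\le C\gamma^n$.
\end{lemma}
\begin{proof}
Fix $n$ and a density $y_0$. Then $\Theta_n^{-1}(y_0)=y_n$, where $y_j=F_{d_j}^{-1}(y_{j-1})$ and $2^{-j}\le d_j\le1$. Put $\ell_j=\log(1/y_j)$ and $B=\sum_{j\ge1}3j\gamma^{-j}<\infty$. We claim that
\begin{equation}\label{levels}
|\gamma^{-j}\ell_j-\ell_0|\le\sum_{i=1}^j3i\gamma^{-i}\le B,\qquad 0\le j\le n,
\end{equation}
provided $\ell_0$ is so large that $\alpha\gamma^{j-1}(\ell_0-B)\ge j\log2-\log c_0$ for all $j\ge1$.

Indeed, if \eqref{levels} holds for $j-1$, then $y_{j-1}^\alpha\le c_0d_j$. Lemma \ref{shocks}(ii) then gives $|\ell_j-\gamma\ell_{j-1}|\le\log4+2j\log2\le3j$, and \eqref{levels} holds for $j$.

Now take $\rho^*=e^{-\ell}$ with $\ell$ large. For all $n\ge 2$,
\[
\log\frac1{a_n}\ge\gamma^n(\ell-B)\ge\gamma^{n-1}(\ell+1+B)\ge\log\frac1{\Theta_{n-1}^{-1}(\rho^*/e)} .
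\]
This is the first assertion. The others follow from the monotonicity of $\Theta_{n-1}$, from $F_1(\rho)>\rho$, and from \eqref{levels}.
\end{proof}

\section{Growth of variation in exact solutions}
\begin{theorem}\label{growth}
Let $\gamma>1$, let $(U_-,U_+)$ be a critical pair, and let $\veps,K,T>0$. Then \eqref{psys} has a piecewise Lipschitz solution $V$ on $[0,T]\times\RR$ with
\[
\|V(0)-U^R\|\le\veps,\qquad \var\rho(T)\ge K,\qquad \var u(T)\ge K .
\]
\end{theorem}

The theorem follows by scaling from a more detailed statement.

\begin{proposition}\label{block}
Let $h_\pm\ge1$, $N\ge2$ and $0<t^\flat<1$. Let $U_-$ and $U_+$ have Riemann invariants $(r,s)=(-2h_-,0)$ and $(0,2h_+)$, respectively. There is a piecewise Lipschitz solution $V$ on $[0,1]\times\RR$ with the following properties, where $C$ depends only on $\gamma$ and $h_\pm$.
\begin{itemize}
\item[(a)] At $t=0$ and for $X<0$, we have $r=-2h_-$, and $s$ is non-increasing with values in $(0,2)$. For $X>0$ the data are piecewise constant and form an $N$-train with left state $U_+$.
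\item[(b)] We have $\rho\ge a_N$ and $|r|+|s|\le C$. The Eulerian form of $V$ is constant for $x<-C$ and for $x>C$.
\item[(c)] At $t=1$ there are $N-1$ disjoint intervals on each of which $r=-1$ and $\rho$ takes every value in $[\rho^*/e,\rho^*]$.
\item[(d)] $\var\rho(t)+\var u(t)\le C$ for $t\le t^\flat$.
\item[(e)] For each $t_*\in[0,1)$ and each $X_*$, the restriction of $V$ to a small rectangle $t_*\le t\le t_*+\veps_*$, $|X-X_*|\le\veps_*$ is of one of the following types:
\begin{itemize}
\item[(S1)] locally Lipschitz for $t>t_*$, with $u_X$ bounded below;
\item[(S2)] Lipschitz on both sides of one backward shock issuing from $(t_*,X_*)$;
\item[(S3)] a Riemann solution centered at $(t_*,X_*)$, consisting of a backward shock and a forward rarefaction.
\end{itemize}
\end{itemize}
\end{proposition}

The solution contains a backward rarefaction issuing from the origin, whose right edge we call $\Gamma$. To the right of $\Gamma$ the invariant $r$ is constant between shocks. The forward characteristics there are therefore broken lines, which we label by a parameter $b$ that increases to the left. We proceed in three steps:
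\begin{itemize}
\item[] {\bf Step 1:} we prescribe the states carried by each broken line.
\item[] {\bf Step 2:} we place the lines so that they do not cross before $t=1$.
\item[] {\bf Step 3:} we continue the solution to the left of $\Gamma$, down to $t=0$.
\end{itemize}

\subsection{Step 1: The states}
Divide $0\le b\le 2N$ into unit intervals, called \emph{stages}, in the order
\[
\mathsf I,\ \mathsf C_N,\ \mathsf M_{N-1},\ \mathsf C_{N-1},\ \dots,\ \mathsf M_1,\ \mathsf C_1 .
\]
Let $n=N$ in the stage $\mathsf I$, and let $n$ be the subscript in the other stages. The line with label $b$ will cross $n$ shocks and carry $n+1$ states. These have densities $\rho_0(b),\dots,\rho_n(b)$ and invariants $r_0=0$, $r_j=-2^{j-n}$ for $j\ge1$. We set $\rho_j=F_{r_{j-1}-r_j}(\rho_{j-1})$, except for $j=1$ in the stages $\mathsf M_n$. The remaining densities are chosen as follows.
\begin{itemize}
\item \emph{Initial stage $\mathsf I$.} The density $\rho_0$ decreases affinely from $\rho_+$ to $a_N$.
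\item \emph{Compression stage $\mathsf C_n$.} The density $\rho_0$ is smooth, non-decreasing and constant near both endpoints. It goes from $a_{n+1}$ to $a_n$ if $n<N$, and it equals $a_N$ if $n=N$.
\item \emph{Merging stage $\mathsf M_n$.} We take $\rho_0\equiv a_{n+1}$. With $d=2^{-n}$, the density $\rho_1$ decreases affinely from $F_d(F_d(a_{n+1}))$ to $F_{2d}(a_{n+1})$; see Lemma \ref{shocks}(i).
\end{itemize}
The states $0,1,\dots,n$ at the beginning of $\mathsf M_n$ are the states $0,2,\dots,n+1$ at the end of $\mathsf C_{n+1}$. At all other junctions the states match with the same indices. Thus the last density $\rho_n(b)$ is continuous on $[0,2N]$. By Lemma \ref{osc},
\begin{equation}\label{output}
\rho_n=\rho^*\ \text{ at the end of each }\mathsf C_n,\qquad
\rho_n\le\rho^*/e\ \text{ at the end of each }\mathsf M_n .
\end{equation}

Put $\lam_j=\lam(\rho_j)$ and $\sigma_0=\lam_0$. For $j\ge1$ let $-\sigma_j$ be the speed of the shock joining the states $j-1$ and $j$. In $\mathsf M_n$ we take for $-\sigma_1$ the speed of the shock from $a_{n+1}$ to $F_{2d}(a_{n+1})$. The Lax inequalities give $\sigma_0<\sigma_1<\dots<\sigma_n$.

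Primes will denote $d/db$. Fix $A$ such that $A^{-1}\le\lam_j,\sigma_j\le A$ and $|\lam_j'|\le A$ in all stages.

\subsection{Step 2: The broken lines}
The line with label $b$ starts at a point $(t_0,X_0)$ of $\Gamma$ and meets the $j$th shock at $(t_j,X_j)$. We therefore need
\begin{equation}\label{geom}
X_j'=-\sigma_jt_j',\qquad X_{j+1}-X_j=\lam_j\Delta_j,\qquad\text{where }\Delta_j:=t_{j+1}-t_j .
\end{equation}
For a large constant $\Lambda$, define $t_0$ and $X_0$ by $t_0(0)=X_0(0)=0$, $X_0'=-\lam_0t_0'$, and
\[
t_0'=\Lambda(1-t_0)\ \text{ in compression stages},\qquad t_0'=0\ \text{ in the other stages}.
\]
In particular $t_0<1$. We use the second equation in \eqref{geom} to define $X_1,\dots,X_n$. The first equation then holds for all $j$ provided
\begin{equation}\label{ode}
(\sigma_{j+1}+\lam_j)\,t_{j+1}'=Z_j(t_{j+1},b),\qquad
Z_j(t,b):=(\sigma_j+\lam_j)\,t_j'-\lam_j'\,(t-t_j),
\end{equation}
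for $0\le j<n$. Equivalently,
\begin{equation}\label{gap}
(\sigma_{j+1}+\lam_j)\,\Delta_j'=-(\sigma_{j+1}-\sigma_j)\,t_j'-\lam_j'\,\Delta_j .
\end{equation}

We solve these linear equations in the direction of \emph{decreasing} $b$, starting from $t_1(2N)=1$. On passing from $\mathsf M_n$ down to $\mathsf C_{n+1}$ we duplicate $t_1$: the values $t_0,t_1,t_2,\dots,t_n$ become $t_0,t_1,t_1,t_2,\dots,t_n$. At all other junctions the $t_j$ are continuous. We also set $t_{n+1}:=1$.

\begin{lemma}\label{order}
If $\Lambda$ is large enough, then:
\begin{itemize}
\item[(i)] $t_0<t_1<\dots<t_n\le1$, except that $t_1=t_2$ at the end of $\mathsf C_n$ for $n\ge2$;
\item[(ii)] $t_j'$, and $Z_j(t,b)$ for $t_j\le t\le t_{j+1}$, are bounded below by a positive constant, with the following exceptions. In $\mathsf I$ we have $t_0'=0$ and $Z_0=|\lam_0'|\,t$. In $\mathsf M_n$ we have $t_0'=t_1'=0$, $Z_0=0$ and $Z_1=|\lam_1'|(t-t_1)$.
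\end{itemize}
\end{lemma}
\begin{proof}
We argue by induction over the stages, from the last to the first, and within each stage by induction on $j$. Put $\Lambda_0=\Lambda$ and $\Lambda_{j+1}=A^{-2}\Lambda_j-\frac12$. Choose $\Lambda$ so large that $\Lambda_0,\dots,\Lambda_{N+1}>0$.

Consider a compression stage, and suppose that $t_j\ge t_0$ and $t_j'\ge\Lambda_j(1-t_0)$. Since $0\le\lam_j'\le A$,
\[
Z_j(t,b)\ge\Big(\frac{2\Lambda_j}{A}-A\Big)(1-t_0)=2A\Lambda_{j+1}(1-t_0)\qquad\text{for }t\le1 .
\]
Let $j<n$. By \eqref{ode}, $t_{j+1}'\ge\Lambda_{j+1}(1-t_0)>0$ whenever $t_{j+1}\le1$. The inequality $t_{j+1}\le1$ holds at the right endpoint, so it persists as $b$ decreases. Next, \eqref{gap} is a linear equation for $\Delta_j$ with a strictly negative source, and $\Delta_j\ge0$ at the right endpoint. Hence $\Delta_j>0$ at all smaller $b$.

Consider now one of the other stages. It is followed by a compression stage, so all $\Delta_j$ with $j<n$ are positive at its right endpoint. If $t_j'\ge0$, then \eqref{gap} gives $\Delta_j>0$ throughout the stage. As $\lam_j'\le0$, equation \eqref{ode} then gives $t_{j+1}'\ge0$, with strict inequality if $\lam_j'<0$. Finally, $\lam_j'<0$ for all $j\ge0$ in $\mathsf I$. In $\mathsf M_n$ we have $\lam_0'=0$ and $\lam_j'<0$ for all $j\ge1$. This proves the lemma.
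\end{proof}

We fix such a $\Lambda$, large enough also that $t_0(2)=1-e^{-\Lambda}\ge t^\flat$. Let $\mathcal L_b$ be the broken line
\[
X=X_j(b)+\lam_j(b)\,(t-t_j(b)),\qquad t_j(b)\le t\le t_{j+1}(b),\qquad 0\le j\le n,
\]
and assign the state $(r_j,\rho_j(b))$ to its $j$th segment. The lines depend continuously on $b$, and at fixed $t$ we have $\partial_bX=-Z_j$. By Lemma \ref{order} they move strictly to the left as $b$ increases. The only exceptions are the following.
\begin{itemize}
\item In $\mathsf I$ the first segments form a centered rarefaction at the origin.
\item In $\mathsf M_n$ the first segment is fixed and carries a fixed state. The second segments form a centered rarefaction at the point where the two leading shocks of $\mathsf C_{n+1}$ meet.
\end{itemize}
We thus obtain a well-defined function on the region swept out by the lines. Between the curves $(t_j,X_j)$ it is a forward simple wave, locally Lipschitz away from the centers of the fans. By \eqref{geom}, these curves are Lax shocks for $j\ge1$. The curve $\Gamma=\{(t_0,X_0)\}$ is a backward characteristic.

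To the right of $\mathcal L_0$ we use the constant states belonging to $b=0$, and we prolong the $N$ shocks as straight lines down to $t=0$. They arrive at the points $X_j+\sigma_jt_j$, which are positive and increase with $j$. They do not meet on the way, because $X_j$, $t_j$ and $\sigma_j$ all increase with $j$.

Finally, we prolong $\Gamma$ as a straight line for $t\ge t_0(2N)$, and we use the constant state $(r,\rho)=(0,a_1)$ between $\Gamma$ and $\mathcal L_{2N}$. The solution is now defined everywhere to the right of $\Gamma$ for $0\le t\le1$.

\subsection{Step 3: The region to the left of $\Gamma$}
Let $s_\Gamma(t)=2h(\rho_0)$ be the value of $s$ on $\Gamma$ at time $t\ge0$. This function is smooth and non-decreasing, with values in $(0,2)$. It is constant for $t\le t_0(2)$ and for $t\ge t_0(2N)$.

For $-2h_-\le r\le0$ and $\beta\ge0$, let $\lam(r,\beta)$ be the sound speed of the state with invariants $(r,s_\Gamma(\beta))$. Then $\lam_r<0\le\lam_\beta$. Consider the linear Volterra system
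\[
P(r,\beta)=\sqrt{\lam(0,\beta)}+\int_r^0\frac{\lam_\beta}{2\lam}\,Q\;dr',\qquad
Q(r,\beta)=\int_0^\beta\frac{-\lam_r}{2\lam}\,P\;d\beta' .
\]
It has a unique smooth solution, obtained by successive approximation. The kernels are non-negative, so $P\ge\sqrt{\lam(0,0)}$, and $Q>0$ for $\beta>0$. Differentiation gives
\[
(P/\sqrt\lam)_r=(Q/\sqrt\lam)_\beta,\qquad(\sqrt\lam\,P)_r=-(\sqrt\lam\,Q)_\beta .
\]
Hence there are functions $t(r,\beta)$ and $X(r,\beta)$, vanishing at $\beta=0$, with
\[
t_r=Q/\sqrt\lam,\qquad t_\beta=P/\sqrt\lam,\qquad X_r=\lam t_r,\qquad X_\beta=-\lam t_\beta .
\]

For $r=0$ we get $t=\beta$ and the curve $\Gamma$. Each curve $r=\mathrm{const}$ is a graph over $t\ge0$ issuing from the origin. At fixed $t>0$ we have $\partial X/\partial r=2\lam t_r>0$. The map $(r,\beta)\mapsto(t,X)$, $\beta>0$, is therefore a diffeomorphism onto the region between the curve $r=-2h_-$ and $\Gamma$. There $r$ and $s=s_\Gamma(\beta)$ are constant along backward and forward characteristics, respectively, so they solve \eqref{psys}. For small $\beta$ this solution is a centered rarefaction.

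Further to the left we take $r=-2h_-$. From the point $(t,X)(-2h_-,\beta)$ we draw the line of slope $\lam(-2h_-,\beta)$ backward in time, and put $s=s_\Gamma(\beta)$ on it. At any earlier time $\tilde t$, the $\beta$-derivative of its position is
\[
-2\lam t_\beta-\lam_\beta\,(t-\tilde t)\le-c<0 .
\]
These lines thus fill the remaining region without crossing, and they define a smooth simple wave.

\subsection{Completing the proof of Theorem \ref{growth}}
\begin{proof}[Proof of Proposition \ref{block}]
Let $V$ be the solution just constructed, restricted to $t\le1$. It is continuous across $\Gamma$, and (a) holds by construction.

The bounds on the states in (b) hold because $h$ increases by less than $1$ across a train. In particular, all Eulerian characteristic and shock speeds are bounded by $C$. The solution is constant to the left of the characteristics $r=-2h_-$ and $\beta=1$, and to the right of $\mathcal L_0$ and the last shock. Each of these four curves either starts at the origin or meets one of $\Gamma$, $\mathcal L_0$ by time $1$. This gives the rest of (b).

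Property (c) follows from \eqref{output}, since the lines $\mathcal L_b$ are strictly ordered at $t=1$.

For $t\le t_0(2)$, only the lines with $b\le2$ and the constant states to their right occur on the right of $\Gamma$. There $\rho$ is non-decreasing and $r$ is non-increasing in $X$. On the left of $\Gamma$, $r$ is non-decreasing and $s$ is non-increasing, so $\rho$ is monotone too. With (b), this proves (d).

For (e), note that near the origin $V$ consists of two centered rarefactions, so that $u_X\ge0$. The points where shocks merge are of type (S3), because the densities are constant near the ends of the compression stages. By Lemma \ref{order} and Step 3, all other points are of type (S1) or (S2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Adding a constant to $u$, we may assume that $s_-=r_+=0$. For small $\delta>0$, apply Proposition \ref{block} with $h_\pm/\delta$ in place of $h_\pm$, and then apply the $\delta$-scaling. By (a), the initial Riemann invariants differ from those of $U^R$ by a function whose supremum and variation are at most an absolute constant times $\delta$. Hence $\|V(0)-U^R\|\le\veps$ for all $N$, once $\delta$ is small. By (c),
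\[
\var\rho(1)\ge(N-1)\,\delta^{1/\alpha}(1-e^{-1})\rho^*,\qquad
\var u(1)\ge(N-1)\,\delta\,(1-e^{-\alpha})h(\rho^*).
\]
It remains to take $N$ large and to dilate $(t,X)$.
\end{proof}

\subsection{TVD fields and finite time blowup}
\begin{theorem}\label{notvd}
Let $\Omega$ be either $\cH$ or a triangle $\{r_0<r<s<s_0\}$, and let $\vp$ be locally Lipschitz on $\Omega$. Suppose that there is a non-decreasing function $G:[0,\infty)\to[0,\infty)$ such that
\[
\var\vp(V(t))\le G\big(\var\vp(V(0))\big)
\]
for all piecewise Lipschitz solutions with values in $\Omega$. This holds, in particular, if $\vp$ is an exact TVD field.

If $\Omega=\cH$, then $\vp$ is constant. If $\Omega$ is a triangle, then $\vp$ is constant near each interior point of the edge $r=s$.
\end{theorem}
\begin{proof}
Fix a state $(\bar r,\bar\rho)$, and take $h_\pm=1$ in Proposition \ref{block}. Apply the $\delta$-scaling with $\delta^{1/\alpha}\rho^*=\bar\rho$, and add $\bar r+\delta$ to $u$. The resulting solutions take values in $\Omega$ for all $N$. In the case of a triangle this requires the state to be close to an interior point of the edge, and it then follows from (b).

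By (a), the data have bounded variation and lie in a compact subset of $\Omega$, uniformly in $N$. So $\var\vp(V(0))$ is bounded. By (c), $\var\vp(V(1))$ is at least $N-1$ times the oscillation of $\rho\mapsto\vp(\bar r,\rho)$ on $[\bar\rho/e,\bar\rho]$. This oscillation must therefore vanish, so $\vp$ does not depend on $s$. By reflection it does not depend on $r$ either.
\end{proof}

\begin{theorem}\label{blowup}
For each $\gamma>1$ there is an entropy solution of \eqref{euler} on $[0,1]\times\RR$, with $\rho>0$ for $x\ne0$, such that $\var\rho(t)+\var u(t)$ is bounded on $[0,t']$ for every $t'<1$, while $\var\rho(1)=\var u(1)=\infty$.
\end{theorem}
\begin{proof}
For $k\ge1$ let $\delta_k=2^{-k}$. Take the solution of Proposition \ref{block} with $h_\pm=1$ and $t^\flat=1-2^{-k}$, apply the $\delta_k$-scaling, and pass to its Eulerian form. Choose $N=N_k$ so large that $\var\rho(1)\ge1$ and $\var u(1)\ge1$. Apply a Galilean transformation with velocity $C_1\delta_k$, and move the initial origin to $x=-C_2\delta_k$. Call the result the $k$th block.

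If $C_1$ is large, the right state of the $k$th block has a larger velocity than the left state of the next one. The Riemann problem between these states, which we place at $x=-\frac34C_2\delta_k$, then has no vacuum. Its solution satisfies $|r|+|s|\le C\delta_k$, with $C$ independent of $C_2$. By (b), if $C_2$ is large, the blocks and the Riemann solutions do not interact for $t\le1$.

Together they define an entropy solution for $x<0$, and we extend it to $x>0$ by reflection. The solution and its fluxes tend to zero uniformly as $x\to0$, so \eqref{euler} holds on the whole line.

For $t\le t'<1$, property (d) shows that all but finitely many blocks contribute at most $C(\delta_k+\delta_k^{1/\alpha})$ to the variation. The same bound holds for the Riemann solutions, and each of the remaining blocks has bounded variation. At $t=1$ every block contributes at least $1$ to both variations.
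\end{proof}

\section{Non-existence of BV solutions}
Fix a critical pair $(U_-,U_+)$. We consider two spaces of Eulerian data $U_0=(\rho_0,u_0)$ with $\inf\rho_0>0$:
\begin{itemize}
\item $\mathcal X_0$ consists of the BV data with $U_0(0\pm)=U_\pm$, with the metric given by $\|\cdot\|$;
\item $\mathcal X_\infty$ consists of the $C^\infty$ data with $U_0(\pm\infty)=U_\pm$ and with all derivatives in $L^1$, with the topology given by the seminorms $\|\partial_x^k\cdot\|_{L^1}$, $k\ge1$.
\end{itemize}
Both are non-empty open subsets of complete metric spaces, so their residual subsets are dense.

\begin{theorem}\label{nonexist}
Let $\gamma>1$.
\begin{itemize}
\item[(i)] For a residual set of data in $\mathcal X_0$, there is no BV solution on $[0,T]$, for any $T>0$ and with any bound.
\item[(ii)] For a residual set of data in $\mathcal X_\infty$, there is no BV solution on $[0,\infty)$, with any bound.
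\end{itemize}
\end{theorem}

Entropy solutions with these data do exist \cite{dip83,lpt,lps}. The theorem says that all of them violate \eqref{question}. For the proof we need to know that no other BV solution can avoid the growth found in Theorem \ref{growth}.

\begin{proposition}\label{unique}
Let $V$ be one of the solutions constructed for Theorem \ref{growth}, with $T=1$. Then the Eulerian form of $V$ is the only BV solution on $[0,1]$ with its initial data.
\end{proposition}

Steps 1 and 2 below adapt the arguments of \cite{dip79,lv,kv,kr19}. We give them in full because the competing solution may contain vacuum, and because shocks merge in $V$. To handle the mergers we compare the two solutions at equal values of the mass coordinate.

Throughout, $U$ is a BV solution with bound $M$ and mass coordinate $m$. We enlarge $M$ so that the values of $V$ lie in the interior of $K_M$.

\subsection{Step 1: Relative entropy away from shocks}
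For a state $W$ with components $\bar\rho>0$ and $\bar u$, set
\begin{align*}
\eta(U|W)&=\tfrac12\rho(u-\bar u)^2+\Pi(\rho)-\Pi(\bar\rho)-\Pi'(\bar\rho)(\rho-\bar\rho),\\
q(U|W)&=u\,\eta(U|W)+(p-\bar p)(u-\bar u).
\end{align*}
For constant $W$, this pair differs from the energy pair in \eqref{euler} by an affine combination of the conserved quantities and their fluxes. At vacuum, $\eta=\bar p$ and $q=\bar p\bar u$. For $U\in K_M$ and $W$ in a compact subset of $\cH$, the function $\eta$ is comparable to $|U-W|^2$, and $|q|\le C\eta$. Distances are measured in the variables $(\rho,\mu)$.

\begin{lemma}\label{relent}
Let $\bar V$ be a locally Lipschitz solution of \eqref{psys} with values in a compact subset of $\cH$. Let $Y(t)$ be Lipschitz, and put $W(t,x)=\bar V(t,m(t,x)-Y(t))$. Assume either that $\bar V$ is Lipschitz, or that $Y=0$ and $\bar u_X$ is bounded below. Then, in the sense of distributions,
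\[
\eta(U|W)_t+q(U|W)_x\le C\eta+C|\dot Y|\sqrt\eta .
\]
\end{lemma}
\begin{proof}
Since $W$ is locally Lipschitz, \eqref{euler} and the product rule bound the left side by a function $R$. With $D=\partial_t+u\partial_x$, it is given by
\[
R=-\rho(u-\bar u)D\bar u+(1-\rho\bar\tau)D\bar p-(u-\bar u)\bar p_x-(p-\bar p)\bar u_x\qquad\text{on }\{\rho>0\},
\]
and by $R=\bar p_t+(\bar p\bar u)_x$ on $\{\rho=0\}$.

On $\{\rho>0\}$, preimages of null sets under $(t,x)\mapsto(t,m-Y)$ are null. So the chain rule gives $DW=\bar V_t-\dot Y\bar V_X$ and $W_x=\rho\bar V_X$ almost everywhere. In the variables $(t,X)$ we have $\bar u_t=-\bar p_X$ and $\bar p_t=-\bar\lam^2\bar u_X$. Therefore
\[
R=-\bar u_X\big[\rho(p-\bar p)+\bar\lam^2(1-\rho\bar\tau)\big]
+\dot Y\big[\rho(u-\bar u)\bar u_X-(1-\rho\bar\tau)\bar p_X\big].
\]
The first bracket equals $\rho\big(p(\tau)-p(\bar\tau)-p'(\bar\tau)(\tau-\bar\tau)\big)$, which lies in $[0,C\eta]$. The second is at most $C|\bar V_X|\sqrt\eta$ in absolute value.

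Almost everywhere on $\{\rho=0\}$ we have $m_t=m_x=0$. Hence $W_x=0$, and $R$ is the time derivative of the pressure of $W$. If $\bar V$ is Lipschitz, this is at most $C(1+|\dot Y|)$. In the other case it is at most $C$, because $\bar p(t,X)-Ct$ is non-increasing in $t$ for each fixed $X$. As $\eta=\bar p$ is bounded below on this set, the estimate follows.
\end{proof}

\subsection{Step 2: Dissipation at a shock}
Write $\Phi(U,W,\nu)=q(U|W)-\nu\,\eta(U|W)$. We call $(U_1,U_2,\nu)$ \emph{admissible} if the jump from $U_1$ on the left to $U_2$ on the right, moving with speed $\nu$, satisfies \eqref{euler}. We allow $U_1=U_2$. The mass flux $f=\rho_i\nu-\mu_i$ is then the same for $i=1,2$, and
\begin{equation}\label{jump}
\Phi(U_2,W,\nu)\le\Phi(U_1,W,\nu)\qquad\text{for every }W .
\end{equation}

\begin{lemma}\label{dissip}
Let $(W_l,W_r)$ range over a compact family of backward shocks, and let $-\bar\sigma$ be the speed in the mass coordinate. There are constants $\theta,c>0$ and a bounded continuous function $v(U)=v(U;W_l)$ on $K_M$ with the following property. If $(U_1,U_2,\nu)$ is admissible and $\nu$ lies between $v(U_1)$ and $v(U_2)$, then $f\le0$ and
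\[
\mathcal D:=\theta\,\Phi(U_2,W_r,\nu)-\Phi(U_1,W_l,\nu)\le-c\,(f+\bar\sigma)^2 .
\]
\end{lemma}
\begin{proof}
Put $g(U)=\eta(U|W_l)-\theta\eta(U|W_r)$ and $\omega=|U_1-W_l|$. There is $C_1$, independent of $\theta$, such that $g(U)\ge\theta$ whenever $|U-W_l|\ge C_1\sqrt\theta$. We denote the slow Eulerian characteristic speed by $\nu_-(U)=u-\sqrt\gamma\rho^\alpha$.

\smallskip
\emph{Backward shocks with $\omega\le2C_1\sqrt\theta$.}
For $z\ge0$ let $S(z)$ be the state with specific volume $\tau_1-z$ on the backward shock curve from $U_1$. Put
\[
\pi(z)=p(\tau_1-z)-p(\tau_1),\qquad J(z)=\sqrt{\pi(z)/z},\qquad J(0)=\lam(\rho_1).
\]
Then $J'>0$. Suppose that $U_2=S(z)$ and $f=-J(z)$. For $z=0$ this means that $U_2=U_1$ and $\nu=\nu_-(U_1)$.

With $\cE=\eta/\rho$, the quantity $\Phi(U_i,W,\nu)$ equals $\Phi_z(U_i,W)$, where
\[
\Phi_z(U,W):=J(z)\,\cE(U|W)+(p-\bar p)(u-\bar u).
\]
Let $k(z)=\cE(U_1|S(z))=\frac32z\pi(z)-\int_0^z\pi$, so that $k'>0$ for $z>0$. By the Rankine--Hugoniot relations, $\Phi_z(S(z),W)-\Phi_z(U_1,W)$ does not depend on $W$. Evaluating it at $W=U_1$ gives
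\[
\Phi_z(S(z),W)-\Phi_z(U_1,W)=J(z)\Big(\int_0^z\pi-\tfrac12z\pi(z)\Big)=-\int_0^zJ'k .
\]
The last equality follows by differentiating and using $\pi=zJ^2$.

Let $z_0=\tau_l-\tau_r$ and take $W=S(z_0)$. Subtracting the identities at $z$ and at $z_0$, we obtain DiPerna's formula
\[
\Phi_z(S(z),S(z_0))=-\int_{z_0}^zJ'\,\big(k-k(z_0)\big)\le-2c_1(z-z_0)^2 .
\]
Here $c_1>0$ is uniform, because $z_0$ is bounded away from zero and $U_2\in K_M$. The function $\Phi_z(U,W)$ is smooth and vanishes to second order at $U=W$. Since $|S(z_0)-W_r|\le C\omega$, it follows that
\[
\Phi_z(U_2,W_r)\le-c_1(z-z_0)^2+C\omega^2 .
\]
The quadratic part of $\Phi_0(U_1,W_l)$ is $\frac12\lam_l\big(u_1-u_l-\lam_l(\tau_1-\tau_l)\big)^2\ge0$. Hence
\[
\Phi_z(U_1,W_l)\ge\big(J(z)-J(0)\big)\cE(U_1|W_l)-C\omega^3 .
\]
For small $\theta$, using $\omega\le2C_1\sqrt\theta$, we conclude that
\begin{equation}\label{near}
\mathcal D\le-c\theta\big((z-z_0)^2+\omega^2\big)\ \text{ if }z\ge\tfrac12z_0,\qquad
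\mathcal D\le-c\theta\ \text{ if }z\le\tfrac12z_0 .
\end{equation}
As $|J(z)-\bar\sigma|\le C(|z-z_0|+\omega)$, the required estimate holds in both cases. We now fix $\theta$.

\smallskip
\emph{Choice of $v$.}
Let $\chi$ be a continuous function of $|U-W_l|$ with values in $[0,1]$. We take it equal to $0$ up to $C_1\sqrt\theta$ and equal to $1$ from $2C_1\sqrt\theta$ on. Set
\[
v=(1-\chi)\,\nu_--\chi L .
\]
We choose $L$ so large that $v\le\nu_-$, and that
\begin{equation}\label{far}
\mathcal D_0(U,\nu):=\theta q(U|W_r)-q(U|W_l)+\nu g(U)\le-1
\end{equation}
whenever $|U-W_l|\ge2C_1\sqrt\theta$ and $\nu\le-L$. Since $f$ is bounded, any bound of $\mathcal D$ by a negative constant implies the required estimate.

Suppose first that $U_1=U_2$. Then $\nu=v(U_1)$, $f\le0$ and $\mathcal D=\mathcal D_0(U_1,\nu)$. If $\omega\le C_1\sqrt\theta$, then $\nu=\nu_-(U_1)$, and \eqref{near} applies with $z=0$. If $C_1\sqrt\theta\le\omega\le2C_1\sqrt\theta$, then $g>0$, so $\mathcal D\le\mathcal D_0(U_1,\nu_-(U_1))\le-c\theta$. For larger $\omega$ we use \eqref{far}.

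Suppose next that $U_1\ne U_2$. The Rankine--Hugoniot relations exclude vacuum on either side, so the jump is a Lax shock. For a shock of either family, $\nu>\nu_-(U_2)\ge v(U_2)$. Hence $\nu\le v(U_1)\le\nu_-(U_1)$. The shock is therefore a backward one, and $f<0$. If $\omega\le2C_1\sqrt\theta$, then \eqref{near} applies. Otherwise $\nu\le-L$, and \eqref{jump} and \eqref{far} give $\mathcal D\le\mathcal D_0(U_1,\nu)\le-1$.
\end{proof}

\subsection{Step 3: Completing the proof of Theorem \ref{nonexist}}
\begin{proof}[Proof of Proposition \ref{unique}]
By continuity in time, there is a largest $t_*$ such that $U$ agrees with the Eulerian form of $V$ on $[0,t_*]$. Suppose that $t_*<1$. Fix $x_*$, put $X_*=m(t_*,x_*)$, and consider the trapezoid
\[
t_*\le t\le t_*+\veps_2,\qquad |x-x_*|\le\veps_1-L_1(t-t_*).
\]
We choose $L_1$ so that $|q|\le L_1\eta$; the lateral sides then contribute with a favorable sign. We take $\veps_1$ small and $\veps_2$ much smaller, so that only the rectangle in Proposition \ref{block}(e) is involved. We claim that $U=V(t,m)$ in the trapezoid.

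In case (S1) this follows from Lemma \ref{relent}, with $Y=0$, and Gronwall's inequality.

In the other two cases, let $X=y(t)$ be the shock, with traces $W_l(t)$ and $W_r(t)$. There is a Lipschitz curve $x=\zeta(t)$, with $\zeta(t_*)=x_*$, such that for almost every $t$ its speed lies between the two values $v(U(t,\zeta(t)\pm);W_l(t))$. Indeed, any uniform limit of solutions of
\[
\dot\zeta_k=k\int_{\zeta_k}^{\zeta_k+1/k}v(U(t,x);W_l(t))\,dx,\qquad \zeta_k(t_*)=x_*,
\]
has this property, since $U(t)$ has one-sided limits. As along any Lipschitz curve, the triple $(U(t,\zeta-),U(t,\zeta+),\dot\zeta)$ is admissible and $\frac d{dt}m(t,\zeta(t))=f$ for almost every $t$; see \cite{daf,lv}. For a comparison function $W$ specified below, put
\[
I(t)=\int_{x<\zeta(t)}\eta(U|W)\,dx+\theta\int_{x>\zeta(t)}\eta(U|W)\,dx ,
\]
with the integrals taken over the trapezoid. In both cases $I(t_*+)=0$.

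In case (S2), let $Y(t)=m(t,\zeta(t))-y(t)$ and $W=V(t,m-Y)$. On each side of $\zeta$ we use the branch of $V$ from the same side of $y$. The traces of $W$ on $\zeta$ are then $W_l$ and $W_r$, and $\dot Y=f+\bar\sigma$. Lemmas \ref{relent} and \ref{dissip} give
\[
\dot I\le CI+C|\dot Y|\sqrt I-c\,\dot Y^2\le C'I-\tfrac c2\,\dot Y^2 .
\]
Hence $I=0$ and $Y=0$, which proves the claim.

In case (S3), let $W=W_l$ for $x<\zeta$. For $x>\zeta$ let $W=\bar V(t,m)$, where $\bar V$ consists of the forward rarefaction alone, continued by the constant $W_r$ to its left. Then $\bar u_X\ge0$. Since $f\le0$ we have $m(t,\zeta(t))\le X_*$, so the right trace of $W$ on $\zeta$ is $W_r$. The two lemmas, with $Y=0$, give
\[
\dot I\le CI-c\,(f+\bar\sigma)^2 .
\]
Thus $I=0$ and $m(t,\zeta(t))=y(t)$, and the claim follows again.

Outside a bounded interval $V$ is constant on each side, and there the argument for (S1) applies with trapezoids of any width. The bounded interval is covered by finitely many of the small trapezoids. So $U=V(t,m)$ on a strip beyond $t_*$, which contradicts the choice of $t_*$.
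\end{proof}

\begin{proof}[Proof of Theorem \ref{nonexist}]
We use the following consequence of Helly's theorem and of the Lipschitz continuity in time. If a sequence of data converges in $L^1_{loc}$, and each of them has a BV solution with bound $M$ on a fixed time interval, then so does the limit.

For $M\in\mathbb N$, let $\mathcal A_M$ be the set of data that have a BV solution with bound $M$. We require this on $[0,1/M]$ in case (i), and on $[0,\infty)$ in case (ii). These sets are closed, and it suffices to show that they have empty interior.

Fix $M$, a datum $U_0$ in the relevant space, and a small $\veps>0$. Apply Theorem \ref{growth} with $T=1$ and $K=M+1$, and write the Eulerian data of the resulting solution as $U^R+w$, where $\|w\|\le\veps$. By Proposition \ref{unique},
\begin{equation}\label{bad}
U^R+w\ \text{ has no BV solution with bound $M$ on $[0,1]$.}
\end{equation}

(i) Let $w_\ell(x)=w(x/\ell)$ for $|x|>\ell^2$, and $w_\ell=0$ otherwise. Then $\|w_\ell\|\le4\veps$ and $U_0+w_\ell\in\mathcal X_0$. As $\ell\to0$,
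\begin{equation}\label{zoom}
(U_0+w_\ell)(\ell\,\cdot)\to U^R+w\qquad\text{in }L^1_{loc}.
\end{equation}
Suppose that $U_0+w_\ell\in\mathcal A_M$ for a sequence $\ell\to0$, with solutions $U_\ell$. The functions $U_\ell(\ell t,\ell x)$ are BV solutions with bound $M$ on $[0,1]$ as soon as $\ell\le1/M$. In view of \eqref{zoom}, this contradicts \eqref{bad}. So $U_0+w_\ell\notin\mathcal A_M$ for all small $\ell$. Since $\veps$ is arbitrary, $U_0$ is not an interior point of $\mathcal A_M$.

(ii) Let $w_\ell$ be the mollification, at scale $\sqrt\ell$, of the function equal to $w(x/\ell)$ for $|x|<\ell^2$ and to $0$ otherwise. Then $U_0+w_\ell\in\mathcal X_\infty$ and
\[
\|\partial_x^kw_\ell\|_{L^1}\le C_k\,\veps\,\ell^{(1-k)/2},\qquad k\ge1 .
\]
Now \eqref{zoom} holds as $\ell\to\infty$. The same argument shows that $U_0+w_\ell\notin\mathcal A_M$ for all large $\ell$, and again $U_0$ is not an interior point.
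\end{proof}

\section{Final remarks}
The solutions in Theorem \ref{growth} contain no vacuum, and their initial densities are bounded above and below by fixed constants. Their densities at positive times, however, are not bounded below uniformly in $K$. By Lemma \ref{osc}, for fixed $\delta$ a variation of order $N$ is reached with density at least $\exp(-C\gamma^N)$. Hence any BV estimate for these data in terms of a lower bound $\rho_{\min}$ on the density of the solution must grow at least like $\log\log(1/\rho_{\min})$.

We have not decided whether the variation can blow up while the density stays uniformly positive, which is the setting of \cite{bcz18}. The data in Theorem \ref{nonexist}(i) have a jump exactly at the threshold for vacuum. For the smooth data in Theorem \ref{nonexist}(ii), the proof does not tell whether the variation becomes unbounded in finite time or only as $t\to\infty$. The question raised in \cite{cj0}, whether vacuum can first appear at a positive time, also remains open.

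Theorem \ref{notvd} concerns exact solutions, as in \cite{cj}, rather than the Glimm interactions of \cite{cj0}. It needs no assumption on asymptotic states. It does not address fields that are defined only on a region away from vacuum.

\end{document}
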